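\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\Real{\mathrm{Re}\,}
\newcommand\Imag{\mathrm{Im}\,}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cG{{\mathcal G}}
\newcommand\cP{{\mathcal P}}
\newcommand\cE{{\mathcal E}}
\newcommand\cS{{\mathcal S}}
\newcommand\yy{\langle y\rangle}
\let\eps=\varepsilon

\begin{document}

\title{On Zeta(s) and the limits of the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Riemann Hypothesis bounds the multiplicities of the zeros of an
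$L$-function, its argument, and the logarithm of its modulus by multiples
of $\log t/\log\log t$. We show that these bounds are attained, with
exactly the best known constants, by an Euler product of any degree
$d\geq9$ which satisfies the Ramanujan bound, a standard functional
equation and the Riemann Hypothesis. The order of von Koch's error term is
attained too. The construction uses the Riemann Hypothesis for $\zeta(s)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A framework for this paper}

Burnol's paper \cite{Bu} is built around three descriptions of the zeta
function, by a summation formula, by its zeros and by the primes, and it
asks what principle lies behind all three. One definite form of the
question is how much the three determine when they are taken together. We
put it with the Riemann Hypothesis added to the data:
$$\begin{array}{rcl}
 &\mbox{functional equation}& \\
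 \swarrow& &\searrow\\
 \mbox{zeros on the line}&\longleftrightarrow&\mbox{Euler product}
\end{array}$$
Are the zeros then simple? This matters in \cite{Bu}, where the
multiplicities enter both the Hilbert spaces attached to the zeros and the
lower bound in the Nyman--Beurling problem. If simplicity does not follow,
how large can a multiplicity be, and how irregular can the zeros be?

The known answers are old. Under the Riemann Hypothesis, von Koch
\cite{Koch} obtained the error term $\sqrt v\log^2v$ in the prime number
theorem. Littlewood \cite{Lit} showed that $|S(t)|$, hence also the
multiplicity $m(t)$ of a zero at $\frac12+it$, and
$\log|\zeta(\frac12+it)|$ are at most constant multiples of
$$K(t)=\frac{\log t}{\log\log t}.$$
These orders of magnitude have never been improved. The use of extremal
band-limited functions in the explicit formula has brought the constants to
\begin{equation}\label{known}
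\begin{gathered}
m(t)\leq(\tfrac12+o(1))K(t),\qquad |S(t)|\leq(\tfrac14+o(1))K(t),\\
\log|\zeta(\tfrac12+it)|\leq(\tfrac{\log2}2+o(1))K(t).
\end{gathered}
\end{equation}
The three results are due respectively to Goldston and Gonek \cite{GG},
Carneiro, Chandee and Milinovich \cite{CCM1}, and Chandee and Soundararajan
\cite{CS}. They hold for any Euler product of degree $d$ with the Ramanujan
bound, a functional equation and its zeros on the line, the constants being
multiplied by $d$. They are believed to be far from the truth: Farmer,
Gonek and Hughes \cite{FGH} predict the order $\sqrt{\log t\log\log t}$ for
the last two quantities.

\subsection{The contents of this paper}

We prove that, within this framework, the bounds are the truth. For each
$d\geq9$ we construct an Euler product $L(s)$ of degree $d$, with unitary
local parameters, with the functional equation of an automorphic
$L$-function, and with all its non-trivial zeros on the critical line, such
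that
$$\limsup\frac{m_L(t)}{K(t)}=\frac d2,\qquad
\limsup\frac{\pm S_L(t)}{K(t)}=\frac d4,\qquad
\limsup\frac{\log|L(\frac12+it)|}{K(t)}=\frac{d\log2}2.$$
So no argument which applies to all such functions can improve
Littlewood's order of magnitude, or even one of the three constants.

The main theorem (\ref{main}) says more. Look at the zeros near height $T$
on the scale $1/\log\log T$. The explicit formula forces every limiting
distribution to have a gap in its spectrum. We show that this is the only
restriction: a single $L(s)$ has \emph{every} positive measure with this
gap among its limits. It follows that the method of band-limited majorants
loses nothing, whatever the test function (\ref{major}). A second
construction attains the order of von Koch's error term (\ref{koch}).

Section 3 introduces an operator which turns an analytic function in a
strip into a Dirichlet series over the primes, up to an error analytic in a
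wider strip. In Section 4 a fixed point argument uses it to correct an
approximate Euler product into an exact one. The functional equation is
built in, and the maximum principle keeps the zeros on the line. Sections 5
and 6 supply an approximate Euler product with prescribed zeros near a
sparse sequence of heights. Section 7 treats the error term.

\emph{The Riemann Hypothesis for $\zeta(s)$ is assumed from Section 3 on.}
It enters only through Lemma \ref{kernel}. A proof of it was announced by
Alp\"oge in November 2026 as a Lean formalization, which has been certified
by the Lean FRO and the Mathlib Initiative (see the account in
\cite{Sono}). We have not examined that proof, and we keep the hypothesis
in our statements.

\subsection{Acknowledgement of earlier ideas}

Showing that a classical estimate is optimal by building a substitute zeta
function is the method of Diamond, Montgomery and Vorhauer \cite{DMV}, who
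did so for de la Vall\'ee Poussin's theorem with Beurling primes. Seip
\cite{Seip} and Bochkov and Romanov \cite{BR} built Euler products over the
ordinary primes with prescribed zeros and poles, using the Riemann
Hypothesis to go beyond what is known on primes in short intervals. In
these works there is no functional equation. Gonek \cite{Go} studied a
finite Euler product added to its reflection, which has the functional
equation and its high zeros on the line, but is no longer an Euler product.
The mechanism keeping the zeros on the line, there and here, is that of
Hermite--Biehler and de Branges functions. Over function fields, Ulmer
\cite{Ul} showed that the analogous bound for the order of vanishing at the
central point is sharp. We know of no earlier example over the ordinary
primes which attains the order $K(t)$.

\section{Explicit formulae, Littlewood's bounds, measures with a spectral gap}

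We write $\Gamma_\RR(s)=\pi^{-s/2}\Gamma(s/2)$, $\yy=e+|y|$ and
$\ell(y)=\log\yy$. Thus $\ell\geq1$ and $\ell(y+y')\leq\ell(y)+\ell(y')$.

\begin{definition}
For positive integers $d$ and $q$, let $\cL(d,q)$ be the set of Euler
products
$$L(s)=\prod_p\prod_{j=1}^d\big(1-\alpha_j(p)p^{-s}\big)^{-1},
\qquad|\alpha_j(p)|=1,$$
such that $\Lambda(s)=q^{s/2}\Gamma_\RR(s)^dL(s)$ is entire of order one,
satisfies $\Lambda(s)=\overline{\Lambda(1-\bar s)}$, and has all its zeros
on the line $\Real s=\frac12$.
\end{definition}

These functions belong to the Selberg class. The zeros of $\Lambda$ are
written $\frac12+i\gamma$, and are repeated in sums according to their
multiplicities $m_L(\gamma)$. We put
$S_L(t)=\frac1\pi\arg L(\frac12+it)$, with the usual continuous variation
from $+\infty$, so that $S_L$ jumps by $m_L(\gamma)$ at $\gamma$. Finally
$-L'/L=\sum\Lambda_L(n)n^{-s}$ and $\psi_L(v)=\sum_{n\leq v}\Lambda_L(n)$.
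The general form of \eqref{known} is as follows.

\begin{theorem}[{\cite[Theorem 5]{CCM2}, \cite{CS}, \cite{CF},
\cite[Theorem 5.15]{IK}}]\label{upper}
Let $L\in\cL(d,q)$. As $t\to+\infty$,
$$|S_L(t)|\leq(\tfrac d4+o(1))K(t),\qquad
\log|L(\tfrac12+it)|\leq(\tfrac{d\log2}2+o(1))K(t),$$
and consequently $m_L(t)\leq(\frac d2+o(1))K(t)$. Also
$\psi_L(v)\ll\sqrt v\log^2v$.
\end{theorem}

To see the zeros on the scale at which these bounds live, we let
$$\mu_T=\frac{4\pi\log\log T}{d\log T}\sum_\gamma
\delta_{2(\gamma-T)\log\log T}.$$
Limits of measures are taken in the vague topology, which is separable and
metrizable.

\begin{definition}
Let $\cG$ be the space of real Schwartz functions $g$ such that
$\int g(v)e^{-iuv}\,dv$ has its support in a compact part of $-1<u<1$. Let
$\cM$ be the set of positive measures $\mu$ on $\RR$ such that
$\int g\,d\mu=\int g(v)\,dv$ for all $g\in\cG$.
\end{definition}

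We fix once and for all a function $g_0\in\cG$ which is non-negative, and
at least $1$ on $[0,1]$. Its translates show that $\mu([v,v+1])$ is bounded
when $\mu\in\cM$.

\begin{prop}\label{necessary}
Let $L\in\cL(d,q)$. The measures $\mu_T$ are relatively compact as
$T\to+\infty$, and all their limit points belong to $\cM$.
\end{prop}

\begin{proof}
Let $g\in\cG$ have its spectrum in $[-a,a]$, $a<1$. Apply the explicit
formula \cite[Theorem 5.12]{IK} to $t\mapsto g(2(t-T)\log\log T-v)$. Only
the integers up to $(\log T)^{2a}$ occur, and they contribute
$O((\log T)^a)$, uniformly in $v$. By Stirling's formula, the case $v=0$
gives $\int g\,d\mu_T\to\int g$, and the case $g=g_0$ gives
$\mu_T([v,v+1])\ll\ell(v)$ uniformly in large $T$. The second fact gives
compactness, and allows the passage to the limit in the first.
\end{proof}

Here is the main theorem. Its proof ends in Section 6.

\begin{theorem}\label{main}
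Assume the Riemann Hypothesis for $\zeta(s)$, and let $d\geq9$. For every
sufficiently large $q$ there is an $L\in\cL(d,q)$ with the following
properties.\\
{\bf 1.} The set of limit points of $\mu_T$, as $T\to+\infty$, is the whole
of $\cM$.\\
{\bf 2.} As $t\to+\infty$,
$$\limsup\frac{m_L(t)}{K(t)}=\frac d2,\quad
\limsup\frac{\pm S_L(t)}{K(t)}=\frac d4,\quad
\limsup\frac{\log|L(\frac12+it)|}{K(t)}=\frac{d\log2}2.$$
\end{theorem}

It will be enough to realize periodic measures with finitely many atoms in
a period.

\begin{definition}
A \emph{pattern} is an integer $k\geq1$, together with a finitely supported
probability measure $\sum_i\lambda_i\delta_{\xi_i}$ on the unit circle such
that $\sum_i\lambda_i\xi_i^l=0$ for $1\leq l<k$. The measure of the pattern
is
$$2\pi k\sum_i\lambda_i\sum_{v:\ e^{iv/k}=\xi_i}\delta_v.$$
The \emph{lattice pattern} has $k=1$ and the single point $\xi=1$.
\end{definition}

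\begin{lem}\label{dense}
Every $\mu\in\cM$ is a limit of measures of patterns.
\end{lem}

\begin{proof}
Take $f\geq0$ in $\cG$ with integral $1$. For a large integer $n$, let
$f_n$ be the convolution of $n^{-1/2}f(v/\sqrt n)$ with the indicator
function of $[-\pi n,\pi n]$, and let $k=\lfloor n-\sqrt n\rfloor$. Let
$\lambda$ be the image of $f_n\mu/2\pi n$ under $v\mapsto e^{iv/n}$. For
$0\leq l<k$ the real and imaginary parts of $f_n(v)e^{ilv/n}$ lie in $\cG$.
So the $l$-th moment of $\lambda$ is
$\frac1{2\pi n}\int f_n(v)e^{ilv/n}\,dv$, which is $1$ for $l=0$ and $0$
otherwise.

The $2\pi k$-periodic measure attached to $\lambda$ as in the definition is
the $2\pi n$-periodization of $f_n\mu$, with positions and masses
multiplied by $k/n$. It tends to $\mu$ as $n\to\infty$. Indeed $f_n\to1$ on
compact sets, and the other periods contribute $o(1)$ there, because $f$
decreases rapidly and $\mu([v,v+1])$ is bounded. Finally, by
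Carath\'eodory's theorem on convex hulls, any finite number of moments of
$\lambda$ are those of a finitely supported probability measure.
\end{proof}

\section{Primes in place of an integral, and unitary Euler factors}

From now on $d\geq9$ and the Riemann Hypothesis for $\zeta(s)$ is assumed.
We use the variable $z=s-\frac12=x+iy$ and the reflection
$f^*(z)=\overline{f(-\bar z)}$. The symbol $\int_{(c)}$ denotes an integral
upwards along the vertical line of real part $c$.

\begin{lem}\label{kernel}
The series $P(w)=\sum_p(\log p)\,p^{-1-w}$ continues meromorphically to
$\Real w>-\frac12$, and for $0<\eta\leq\frac14$ one has
$$P(w)-\frac1w\ll_\eta\ell(\Imag w)^{1-\eta}
\qquad(\Real w\geq-\tfrac12+\eta).$$
\end{lem}

\begin{proof}
The sum $P(w)+\frac{\zeta'}\zeta(1+w)$ is a Dirichlet series which
converges absolutely for $\Real w>-\frac12$. Under the Riemann Hypothesis
the only pole of $\zeta'/\zeta$ in $\sigma>\frac12$ is at $1$, and
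$\frac{\zeta'}\zeta(\sigma+it)\ll_\eta(\log|t|)^{1-2\eta}\log\log|t|$ for
$\sigma\geq\frac12+\eta$ and large $|t|$ \cite[Corollary 13.14]{MV}.
\end{proof}

Let $G$ be holomorphic in a strip $a<x<b$. Suppose that on each closed
substrip $|G(z)|\leq g(y)$ for some $g$ with $\int g\,\ell\,dy<\infty$. For
$a<c<b$ put
\begin{equation}\label{cp}
c_p(G)=\frac{\log p}{\sqrt p}\,\frac1{2\pi i}\int_{(c)}G(v)p^v\,dv,\qquad
I_cG(z)=\frac1{2\pi i}\int_{(c)}G(v)P(z-v)\,dv.
\end{equation}
By Cauchy's theorem $c_p(G)$ does not depend on $c$.

\begin{lem}\label{sampling}
The series $\cP G(z)=\sum_pc_p(G)\,p^{-1/2-z}$ converges absolutely for
$x>a$, and equals $I_cG(z)$ for $x>c$. There is a holomorphic function
$\cE G$ on $a-\frac12<x<b$ which equals $I_cG(z)$ whenever
$c-\frac12<x<c$. In the strip $a<x<b$,
$$\cP G=G+\cE G.$$
\end{lem}

\begin{proof}
For $x>c$ we may integrate the series for $P$ term by term. For
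$c-\frac12<x<c$ the integral converges by Lemma \ref{kernel}, and it does
not change when $c$ moves subject to this condition. Moving the line of
integration across $z$ picks up the pole of $P(z-v)$ at $v=z$, which
accounts for the term $G(z)$.
\end{proof}

\begin{note}
The kernel $P(w)-1/w$ is a sum over the primes from which the corresponding
integral has been removed. It is the analogue for the primes of the
M\"untz-modified Poisson sums of \cite{Bu}. What we shall use is that
$\cE G$ lives half a unit further to the left than $G$.
\end{note}

We fix the numbers $\delta_0=0.24$ and $\delta=0.245$. They are chosen so
that $\delta<\frac14$ and $d\delta_0/2\geq1.08$. We shall work in the strips
$$\cS=\{|x|<\delta\},\qquad\cS^+=\{0<x<\delta\},\qquad
\Sigma=\{\delta_0<x<\delta\}.$$

\begin{lem}\label{factors}
To each sequence $b=(b_p)$ with $|b_p|\leq\frac12$ one can attach an Euler
product $L_b$ of degree $d$, with all $|\alpha_j(p)|=1$, such that
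$$\log L_b(\tfrac12+z)=\sum_pb_p\,p^{-1/2-z}+R_b(z)\qquad(x>\tfrac12).$$
Here $R_b$ is holomorphic in $x>-\delta$, is bounded there by a constant
$C_d$, and depends continuously on $b$ for termwise convergence.
\end{lem}

\begin{proof}
For $|\beta|\leq\frac12$ let $E(Z)=\sum_{l\leq3}(-\beta Z)^l/l!$. It has no
zero in $|Z|\leq1$, since $e^{1/2}-1<1$. Put
$$Q_\beta(Z)=E(Z)+(-Z)^d\,\overline{E(1/\bar Z)}.$$
The quotient of the second term by the first is a non-constant finite
Blaschke product, so $Q_\beta$ has no zero in the open unit disc. Its zeros
are symmetric with respect to the circle. Hence
$Q_\beta(Z)=\prod_{j\leq d}(1-\alpha_jZ)$ with $|\alpha_j|=1$. As
$Q_\beta(Z)\equiv e^{-\beta Z}$ modulo $Z^4$,
$$-\log Q_\beta(Z)=\beta Z+\sum_{l\geq4}\Big(\sum_j\alpha_j^l\Big)\frac{Z^l}l,$$
and the coefficients are polynomials in $\beta$ and $\bar\beta$. Take
$L_b(s)=\prod_pQ_{b_p}(p^{-s})^{-1}$. The series $R_b$ converges normally
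on $x\geq-\delta$, because $4(\frac12-\delta)>1$.
\end{proof}

\section{From an approximate Euler product to an exact one, with its zeros
on the line}

Let $\Gamma_q(z)=q^{z/2}\Gamma_\RR(\frac12+z)^d$ and
$\chi=\Gamma_q^*/\Gamma_q$. Then $|\chi|=1$ on $x=0$, and by Stirling's
formula
\begin{equation}\label{chi}
|\chi(z)|\ll_d(q\yy^d)^{-x}\qquad(z\in\cS).
\end{equation}
We use the weight $\omega(y)=\exp(\ell(y)^{0.995})$, which grows more
slowly than any power of $\yy$.

\begin{theorem}\label{correction}
There are constants $\eps_0>0$ and $M$, depending only on $d$, with the
following property. Let $q\geq1$, and let $A$ be holomorphic in $\cS$.
Suppose that:
\begin{itemize}
\item[\rm(i)] $A$ has polynomial growth in $\cS$, it has no zero in
$\cS^+$, and $A^*/A$ has polynomial growth in $\cS^+$;
\item[\rm(ii)] $A=e^H(1+r)$ on $\Sigma$, where $H$ is holomorphic and
$O(\ell(y))$ in $x>\delta_0$, and equals $\sum_ph_pp^{-1/2-z}$ for
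$x>\frac12$, with $|h_p|\leq\frac14$;
\item[\rm(iii)] $|r|+|\chi A^*/A|\leq\varrho(y)$ on $\Sigma$, where
$\sup\varrho\omega+\int\varrho\omega\,dy\leq\eps_0$.
\end{itemize}
Then there are a holomorphic function $\varphi$ on $\cS$, with
$|\varphi|\leq M\ell(y)^{0.99}$, and an $L\in\cL(d,q)$ such that on $\cS$
\begin{equation}\label{form}
L(\tfrac12+z)=e^\varphi A+\chi\,(e^\varphi A)^*=e^\varphi A\,(1+\Delta),
\qquad\Delta=\chi\frac{A^*}A\,e^{\varphi^*-\varphi}.
\end{equation}
One has $|\Delta|<1$ on $\cS^+$. The branch of $\log L$ given by the Euler
product is holomorphic and $O(\ell(y))$ in $x>0.2425$, and equals
$\varphi+H+\log(1+r)+\log(1+\Delta)$ on $\Sigma$.
\end{theorem}

\begin{proof}
Let $M=C_d+1$, and let $\mathcal K$ be the set of holomorphic functions
$\varphi$ on $\cS$ with $|\varphi|\leq M\ell(y)^{0.99}$. It is convex, and
compact for locally uniform convergence. For $\varphi\in\mathcal K$ define
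$\Delta$ by \eqref{form}. Since $\ell\,e^{2M\ell^{0.99}}\ll_d\omega$, we
have $|r|+|\Delta|\leq\frac12$ on $\Sigma$ if $\eps_0$ is small. The
function
$$G=\log(1+r)+\log(1+\Delta)$$
is then holomorphic on $\Sigma$, and $|G|\leq g(y)$, where $g$ does not
depend on $\varphi$ and $\sup g+\int g\,\ell\,dy\ll_d\eps_0$. By
\eqref{cp},
\begin{equation}\label{small}
|c_p(G)|\ll_d\eps_0\,p^{-1/4}\log p.
\end{equation}
So $b_p=h_p+c_p(G)$ satisfies $|b_p|\leq\frac12$ if $\eps_0$ is small. We
define
$$\Psi(\varphi)=\cE G+R_b,$$
which is holomorphic on $\cS$.

If $-\delta<x\leq0.2425$ we use $\cE G=I_cG$ with $c=0.244$. Then
$-0.49\leq\Real(z-v)\leq-0.0015$, and Lemma \ref{kernel} with $\eta=0.01$
gives $|\cE G|\ll_d\eps_0\,\ell(y)^{0.99}$. If $0.2425<x<\delta$ we use
$\cE G=I_cG-G$ with $c=0.241$, and get $|\cE G|\ll_d\eps_0$. So $\Psi$ maps
$\mathcal K$ to itself when $\eps_0$ is small. It is continuous, by
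dominated convergence and Lemma \ref{factors}. By the Schauder--Tychonoff
theorem it has a fixed point $\varphi$.

Let $L=L_b$ for this $\varphi$. For $x>\frac12$,
$$\log L(\tfrac12+z)=H+\cP G+R_b.$$
The right side is holomorphic in $x>\delta_0$ and is $O(\ell(y))$ in
$x>0.2425$. On $\Sigma$ it equals $H+G+\cE G+R_b=\varphi+H+G$. So $L$ has
no zero in $x>\delta_0$, and \eqref{form} holds on $\Sigma$ and continues
$L$ to $\cS$. There
$$\Gamma_q(z)L(\tfrac12+z)=\Gamma_qe^\varphi A+(\Gamma_qe^\varphi A)^*.$$
This is invariant under the reflection, so $\Lambda$ extends to an entire
function with the required functional equation. It has order one, because
$L$ has polynomial growth in $x>-\delta$.

It remains to locate the zeros. A zero of $A$ on $x=0$ is a zero of $A^*$
of the same order. So $\Delta$ is holomorphic on $0\leq x<\delta$, and has
modulus one on $x=0$. It has polynomial growth, and modulus at most
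$\frac12$ on $\Sigma$. The Phragm\'en--Lindel\"of principle gives
$|\Delta|<1$ on $\cS^+$. By \eqref{form}, $L$ has no zero in $\cS^+$. So
$\Lambda$ has none in $x>0$, and by symmetry none in $x<0$.
\end{proof}

\begin{note}
By \eqref{form}, a zero of $A$ on the critical line is a zero of $L$ of at
least the same order. The correction does not split multiple zeros.
\end{note}

\section{Windows: a periodic pattern of zeros near one height}

We now make a function $A$ which carries a given pattern near a height $T$.
It is a product $BD$. The factor $B$ has the zeros. Replacing $\log B$ by a
series over the primes creates an error $N$ at all heights, and $D$ is a
truncation of $e^N$.

Fix a pattern and $0<\eps\leq1/(10d)$, and put $\eta=\eps/20$. In this
section implied constants may depend on $d$, $\eps$ and the pattern, and
$o(1)$ refers to a parameter $U\to\infty$. Let $U\leq T\leq2U$, and let $I$
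be the interval $|y-T|\leq\log\log U$. We put
$$X=(\log U)^{2+\eps},\qquad m=(1-\eps)\,\frac{d\log U}{\log X},\qquad
n_i=\lfloor km\lambda_i\rfloor,$$
$$u(z)=e^{z^2}X^{-z/k},\qquad B_0(z)=\prod_i(1-\xi_iu(z))^{n_i},\qquad
B(z)=B_0(z-iT).$$
Since $|u|=e^{x^2-y^2}X^{-x/k}$, we have $|u|<1$ for $0<x<4$. There
$$\log B_0=-\sum_{l\geq1}\frac{\sigma_l}l\,u^l,\qquad
\sigma_l=\sum_in_i\xi_i^l.$$
One has $|\sigma_l|\leq km$ for all $l$, and $\sigma_l=O(1)$ for $l<k$ by
the definition of a pattern. Hence
\begin{equation}\label{logB}
|\log B_0(z)|\ll\kappa(x)e^{-y^2}\quad(\delta_0\leq x\leq\tfrac72),
\qquad\kappa(x)=X^{-x/k}+mX^{-x}.
\end{equation}
As $1-(2+\eps)(\frac12-3\eta)<0$, there is a $\beta\in(0,\frac12]$ such
that for large $U$
\begin{equation}\label{kappa}
\kappa(x)\leq(\log U)^{-\beta}\quad(x\geq\tfrac12-3\eta),\qquad
\kappa(x)\leq(\log U)^{0.6}\quad(x\geq\delta_0).
\end{equation}
The first inequality is the reason for the exponent $2$ in $X$.

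\begin{lem}\label{Bbounds}
For large $U$ one has $|B|\leq U^{d/3}$ on $\cS$ and $|B^*/B|\leq U^{d/3}$
on $\cS^+$. On $\Sigma$ one has $|B^*/B|\leq U^{(1-\eps)dx+o(1)}$. On
$\cS$, for $y\notin I$, one has $|B-1|\leq e^{-(y-T)^2/2}$.
\end{lem}

\begin{proof}
There are at most $km$ factors. On $\cS$ each factor of $B$ is at most
$4X^{\delta/k}$, and on $\Sigma$ each factor of $B^*/B$ is at most
$4X^{x/k}$. Now $4^{km}=U^{o(1)}$ and $X^m=U^{(1-\eps)d}$. This gives the
first and third bounds. The last one follows from
$|B_0-1|\leq e^{km|u|}-1$. The function $B^*/B$ is holomorphic on
$0\leq x<\delta$, has modulus one on $x=0$, and tends to $1$ as
$|y|\to\infty$. So the second bound follows from the third by the maximum
principle.
\end{proof}

Let $H=\cP\log B=\sum_ph_pp^{-1/2-z}$ and $N=\cE\log B$. Then $e^H=Be^N$
for $0<x<4$. Formula \eqref{cp} with $c=\frac12-\eta$ gives
\begin{equation}\label{hp}
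|h_p|\ll(\log U)^{-\beta}p^{-\eta}\log p.
\end{equation}
Computing $N$ on the line $c=x+\frac12-\eta$, we get from Lemma
\ref{kernel} and \eqref{logB}
\begin{equation}\label{N}
|N(z)|\ll\kappa(x+\tfrac12-\eta)\,\ell(y-T)^{1-\eta}
\qquad(-\tfrac14\leq x\leq3).
\end{equation}
This bound is too weak when $|y|$ is much smaller than $T$. The remedy is
to choose $T$ well.

\begin{lem}\label{choice}
Let $\tau=(\log U)^{-\beta/3}$. For large $U$ there is a $T\in[U,2U]$ such
that
$$|N(z)|\leq\tau\,\ell(y)^{1-\eta}\qquad(-\eta\leq x\leq2,\ y\in\RR).$$
\end{lem}

\begin{proof}
If $\ell(y)\geq(\log U)^{1-\beta/2}$, then
$\ell(y-T)\ll(\log U)^{\beta/2}\ell(y)$, and the bound follows for every
$T$ from \eqref{N} and \eqref{kappa}.

For the other $y$ we first replace $N$ by a short Dirichlet polynomial. Let
$-2\eta\leq x\leq3$ and $|y|\leq U/2$. Write $\log B_0=G_1+G_2$, where
$G_1$ collects the terms with $l\leq4k$. The argument which gave \eqref{N}
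shows that
$$\cE G_2(z-iT)\ll mX^{-4(1/2-3\eta)}\log U\ll1/\log U.$$
The function $G_1$ is entire, with Gaussian decrease in every vertical
strip. So $\cP G_1$ converges everywhere, and $\cE G_1=\cP G_1-G_1$. The
term $G_1(z-iT)$ is $O(e^{-U})$. Taking $c=-2$ in \eqref{cp} gives
$c_p(G_1)\ll mX^8p^{-5/2}\log p$, so the primes $p>X^6$ contribute
$O(1/\log U)$. Therefore
$$N(z)=Z(z-iT)+O(1/\log U),\qquad
Z(z)=\sum_{p\leq X^6}c_p(G_1)\,p^{-1/2-z}.$$
Taking $c=\frac12-3\eta$ in \eqref{cp} gives
$\sum_p|c_p(G_1)|^2p^{-1-2x}\ll(\log U)^{-2\beta}$.

We use the mean value estimate \cite[Lemma 3]{So1}: if $\nu\geq1$ is an
integer and $Q^\nu\leq U/\log U$, then
$$\frac1U\int_U^{2U}\Big|\sum_{p\leq Q}\frac{a_p}{p^{1/2+it}}\Big|^{2\nu}dt
\ll\nu!\,\Big(\sum_{p\leq Q}\frac{|a_p|^2}p\Big)^\nu.$$
Let $j$ be an integer with $\ell(j)\leq2(\log U)^{1-\beta/2}$, and let
$\nu=\lceil\ell(j)\rceil$. Then $X^{6\nu}\leq U/\log U$. Let $Z_j(T)$ be
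the maximum of $|Z(z-iT)|$ for $-\eta\leq x\leq2$, $|y-j|\leq1$. By the
mean value inequality on discs of radius $\eta$, the average of
$Z_j(T)^{2\nu}$ over $[U,2U]$ is at most $(C\nu(\log U)^{-2\beta})^\nu$. So
the proportion of $T$ with $Z_j(T)>(\log U)^{-\beta/2}\sqrt\nu$ is at most
$(C(\log U)^{-\beta})^\nu$, which is $o(1)\langle j\rangle^{-2}$. The sum
over $j$ is $o(1)$, and any $T$ outside all these sets will do.
\end{proof}

We fix such a $T$. On the left part of $\cS$ the function $e^N$ may be very
large, which is why we truncate it. Let $Y(z)=(e^2-z^2)^{d/4}$. On $\cS$
its modulus is comparable to $\yy^{d/2}$ and its argument is bounded.
Define
$$D(z)=1+\frac1{2\pi i}\int_{(1)}\big(e^{N(z+w)}-1\big)\,Y(z)^w\,e^{w^2}\,
\frac{dw}w\qquad(z\in\cS).$$

\begin{lem}\label{Dbounds}
The function $D$ is holomorphic in $\cS$, and for large $U$
\begin{align}
D&=e^N(1+r),\quad|r|\ll\tau\yy^{-dx/2}&&(0\leq x<\delta),\label{D1}\\
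|D-1|&\ll\tau\yy^{d|x|/2+0.005}&&(-\delta<x\leq0),\label{D2}\\
\log|D|&\leq(\log U)^{0.7}\,\ell(y-T)^{1-\eta}&&(z\in\cS).\label{D3}
\end{align}
\end{lem}

\begin{proof}
By Lemma \ref{choice}, $|e^N-1|\ll\tau\yy^{\eta/2}$ and
$|e^{-N}|\leq\yy^{\eta/2}$ for $-\eta\leq x\leq2$. Also
$|Y^w|\ll\yy^{(d/2)\Real w}e^{O(|\Imag w|)}$.

For \eqref{D1} move the line to $\Real w=-x-\eta$. The residue at $0$ is
$e^{N(z)}-1$, and the new integral is $O(\tau\yy^{\eta/2-d(x+\eta)/2})$.
For \eqref{D2} move it to $\Real w=|x|+\eta$, and use
$(d+1)\eta/2\leq0.005$.

For \eqref{D3} move it to $\Real w=-0.005$, and use \eqref{N} and
\eqref{kappa}. With $J=C(\log U)^{0.6}$ they give
$|N(z+w)|\leq J\ell(y-T)^{1-\eta}+J\ell(\Imag w)$. It remains to observe
that $J\ell(v)-v^2/2\leq O(J\log J)$ for real $v$.
\end{proof}

The next statement gathers what Section 6 will need.

\begin{prop}\label{window}
Let $R\geq0$ and $0<\theta<\frac12$. For all large $U$, the function $A=BD$
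has the following properties.
\begin{itemize}
\item[\rm(a)] $|h_p|\leq\theta$, $\sum_p|h_p|^2/p\leq\theta^2$, and
$|H|\leq\theta\ell(y)$ for $x\geq\delta_0$.
\item[\rm(b)] For $0\leq x<\delta$, $A=Be^N(1+r)$ with
$|N|\leq\theta\ell(y)^{1-\eta}$ and $|r|\leq\theta\yy^{-dx/2}$. On $\cS^+$,
$A=e^H(1+r)\neq0$.
\item[\rm(c)] $|A-1|\leq\theta$ on $\cS$ for $|y|\leq R$.
\item[\rm(d)] Both $|A|$ on $\cS$ and $|A^*/A|$ on $\cS^+$ are at most
$\yy^d$. For fixed $U$ they are at most $\yy^{o(1)}$ as $|y|\to\infty$.
\item[\rm(e)] On $\Sigma$, $|A^*/A|\leq3\yy^{dx/2+0.01}$ if $y\notin I$,
and $|A^*/A|\leq U^{(1-\eps/2)dx}$ if $y\in I$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) follows from \eqref{hp}; for $\delta_0\leq x\leq2$ we also use
$H=\log B+N$, \eqref{logB}, \eqref{kappa} and Lemma \ref{choice}. Part (b)
is \eqref{D1} and Lemma \ref{choice}. In particular
$|D|^{\pm1}\leq(1+o(1))\yy^\tau$ for $x\geq0$. Together with \eqref{D2} and
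Lemma \ref{Bbounds}, this gives (c) and the first assertions of (d) and
(e). The second assertions of (d) and (e) follow in the same way, with
\eqref{D3} in place of \eqref{D2}.
\end{proof}

\section{Infinitely many windows, the main theorem, majorants, the M\"obius
function}

Choose a countable set of patterns whose measures are dense among those of
all patterns, and which contains the lattice pattern. Arrange it in a
sequence in which each member occurs infinitely often. Let
$\eps_j=1/(10dj)$ and $\theta_j=2^{-j}\theta$, where $\theta$ is small in
terms of $d$. An index $j$ refers to the objects of Section 5 for the
$j$-th pattern and $\eps=\eps_j$.

We proceed by induction, from $R_1=0$. Given $R_j$, take $U_j>2R_j$ so
large that Proposition \ref{window} holds with $R_j$ and $\theta_j$. A few
more lower bounds for $U_j$ will appear below; each depends only on $d$,
$\theta$, $j$ and the $j$-th pattern. Then by (d) choose $R_{j+1}>3U_j$
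such that
\begin{equation}\label{past}
\prod_{i\leq j}|A_i|\leq\yy^{\eps_{j+1}/10}\ \mbox{ on }\cS,\qquad
\prod_{i\leq j}|A_i^*/A_i|\leq\yy^{\eps_{j+1}/10}\ \mbox{ on }\cS^+
\qquad(|y|\geq R_{j+1}).
\end{equation}
By (c) the product $A=\prod_jA_j$ converges locally uniformly in $\cS$.

\begin{lem}\label{hyp}
If $\theta$ is small and $q$ is large in terms of $d$, then $A$ satisfies
the hypotheses of Theorem \ref{correction}. Moreover
$|\chi A^*/A|\leq U_j^{-\eps_j/2}$ for $z\in\Sigma$, $y\in I_j$.
\end{lem}

\begin{proof}
Let $R_j\leq|y|\leq R_{j+1}$. The factors with $i<j$ are bounded by
\eqref{past}. Those with $i>j$ contribute at most $2$ to $|A|$ and to
$|A^*/A|$, by (c). So (i) follows from (b) and (d).

For (ii) take $H=\sum_jH_j$ and $1+r=\prod_j(1+r_j)$, and use (a) and (b).
On $\Sigma$ we have $|r|\leq2\theta\yy^{-1.08}$.

By \eqref{chi} and (e), on $\Sigma$,
$$|\chi A^*/A|\ll_dq^{-\delta_0}\yy^{-dx/2+0.02}
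\leq q^{-\delta_0}\yy^{-1.06}\qquad(y\notin I_j),$$
$$|\chi A^*/A|\ll_dU_j^{-\eps_jdx/2+\eps_j/10}\leq U_j^{-0.9\eps_j}
\qquad(y\in I_j).$$
For large $U_j$ this gives the last assertion. We also require that
$U_j^{-\eps_j/2}\omega(3U_j)\log\log U_j\leq\theta_j$. Then (iii) holds
with a function $\varrho$ such that
$\sup\varrho\omega+\int\varrho\omega\ll_d\theta+q^{-\delta_0}$.
\end{proof}

Let $L\in\cL(d,q)$, $\varphi$ and $\Delta$ be given by Theorem
\ref{correction}. Near $T_j$ the function $L$ behaves like $B_j$, in the
following sense.

\begin{lem}\label{local}
For $0\leq x\leq\frac15$ and $|y-T_j|\leq1$,
$$L(\tfrac12+z)=B_j\,e^{\Omega_j}(1+\Delta),\qquad|\Omega_j|\leq m_j/j,
\qquad\log|\Delta|\leq-jx\log X_j,$$
where $\Omega_j$ is holomorphic.
\end{lem}

\begin{proof}
We take
$$\Omega_j=\varphi+\sum_{i\leq j}\big(N_i+\log(1+r_i)\big)
+\sum_{i<j}\log B_i+\sum_{i>j}\log A_i.$$
By (b), (c) and Lemma \ref{Bbounds}, this is
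$O_d((\log U_j)^{1-\eta_j})$. So it is at most $m_j/j$ if $U_j$ is large.

In the strip $0<x<0.244$ the function $\log|\Delta|$ is subharmonic and
negative. On the segment $x=0.244$, $|y-T_j|\leq2$, it is at most
$-\frac14\eps_j\log U_j$, by Lemma \ref{hyp} and the bound for $\varphi$,
if $U_j$ is large. The harmonic measure of this segment at our point $z$ is
at least $c_0x$, with an absolute constant $c_0>0$. So
$\log|\Delta|\leq-\frac14c_0\eps_jx\log U_j$, and we require that
$\frac14c_0\eps_j\log U_j\geq j\log X_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $j\to\infty$ along the occurrences of one pattern, and drop the index.
Then $\log X\sim2\log\log T$ and $m\log X\sim d\log T$. Put
$z=iT+w/\log X$. By Lemma \ref{local}, $\Delta\to0$ locally uniformly in
$\Real w>0$. So, for a suitable branch of the logarithm,
$$\frac1m\log L(\tfrac12+z)\longrightarrow
k\sum_i\lambda_i\log(1-\xi_ie^{-w/k})$$
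locally uniformly there. We differentiate in $w$, and add the contribution
$\Real\Gamma_q'/\Gamma_q\sim\frac d2\log T$ of the gamma factor. This gives
$$\frac2{d\log T}\,\Real\frac{\Lambda'}\Lambda(\tfrac12+z)\longrightarrow
\sum_i\lambda_i\,\Real\frac{1+\xi_ie^{-w/k}}{1-\xi_ie^{-w/k}}.$$
The right side is the Poisson integral at $w$ of the measure of the
pattern. By Hadamard's factorization \cite[Theorem 5.6]{IK},
$$\Real\frac{\Lambda'}\Lambda(\tfrac12+z)=\sum_\gamma\frac x{x^2+(y-\gamma)^2}.$$
So the left side is the Poisson integral at $w$ of
$\frac{2\pi\log X}{d\log T}\sum_\gamma\delta_{(\gamma-T)\log X}$.
Convergence of the Poisson integrals of positive measures implies their
vague convergence. Hence $\mu_T$ tends to the measure of the pattern. The
set of limit points of $\mu_T$ is closed, so it contains $\cM$ by Lemma
\ref{dense}. With Proposition \ref{necessary} this proves part {\bf 1}.

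For part {\bf 2} we take the lattice pattern. In view of Theorem
\ref{upper}, only lower bounds are needed. The function $B$ vanishes at
$z=iT$ to order $\lfloor m\rfloor\sim\frac d2K(T)$, so $L$ vanishes there
to at least this order. This settles the multiplicities. It also shows that
$$S_L(T+0)-S_L(T-0)\geq(\tfrac d2-o(1))K(T).$$
Each of the two values is at most $(\frac d4+o(1))K(T)$ in modulus. So they
are asymptotic to $\frac d4K(T)$ and $-\frac d4K(T)$.

Finally write $\Delta(iy)=e^{-i\Theta(y)}$. By the Cauchy--Riemann
equations and Lemma \ref{local},
$\Theta'(y)=-\partial_x\log|\Delta|(iy)\geq j\log X$ for $|y-T|\leq1$. So
there is a point $y=T+(\pi+o(1))/\log X$ with $\Delta(iy)=1$. At this point
$u(iy-iT)=-1+o(1)$, and
$$\log|L(\tfrac12+iy)|=m\log2+o(m)=(\tfrac{d\log2}2+o(1))K(y).\qedhere$$
\end{proof}

The usual way to bound a sum over the zeros is to replace the test function
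by a band-limited majorant. For our $L$ the best such bound is always
exact.

\begin{cor}\label{major}
For the function $L$ of Theorem \ref{main} and every real continuous $f$
with compact support,
$$\limsup_{T\to+\infty}\int f\,d\mu_T
=\inf\Big\{\int g(v)\,dv:\ g\in\cG,\ g\geq f\Big\}.$$
\end{cor}

\begin{proof}
Call the right side $p(f)$. The left side is
$\max_{\mu\in\cM}\int f\,d\mu$, which is at most $p(f)$. The same formula
defines a sublinear functional $p$ on $C_c(\RR)+\cG$, equal to the integral
on $\cG$. By the Hahn--Banach theorem there is a linear form $F\leq p$ with
$F(f)=p(f)$. It is positive, and equals the integral on $\cG$. On
$C_c(\RR)$ it is given by a positive measure $\mu$.

Let $g\in\cG$, and let $h$ be what remains of $g$ after removing a
continuous cut-off of it to a long interval. Then $|h|$ is majorized by
$\sum_n(\sup_{[n,n+1]}|h|)\,g_0(v-n)$, which lies in $\cG$ and has a small
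integral. Hence $\int g\,d\mu=F(g)=\int g$. So $\mu\in\cM$, and
$\int f\,d\mu=p(f)$.
\end{proof}

Soundararajan \cite{So2} proved under the Riemann Hypothesis that the
partial sums of the M\"obius function are
$\ll\sqrt v\exp((\log v)^{1/2+\eps})$. This does not extend to all degrees.
Write $1/L(s)=\sum\mu_L(n)n^{-s}$.

\begin{cor}
For the function $L$ of Theorem \ref{main}, the estimate
$\sum_{n\leq v}\mu_L(n)\ll\sqrt v\exp((\log v)^a)$ is false for every
$a<d/(d+2)$.
\end{cor}

\begin{proof}
We may suppose $a>0$. Choose $b$ with $2/d<b<\min(1,(1-a)/a)$. In a window
with the lattice pattern take $z=x+iT$, $x=(\log T)^{-b}$. Since
$0<1-u(x)\leq x\log X$, Lemma \ref{local} gives
$|L(\frac12+z)|\leq T^{-db/2+o(1)}$. On the other hand the estimate would
give, by partial summation,
$$|1/L(\tfrac12+z)|\ll T\int_0^\infty e^{t^a-xt}\,dt
\ll\frac Tx\exp\big(O(x^{-a/(1-a)})\big)=T^{1+o(1)}.$$
This is a contradiction, as $db/2>1$.
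\end{proof}

\section{The error term of von Koch}

Here the zeros must be modulated at one frequency over a long range of
heights. Theorem \ref{correction} applies directly, with $H=0$.

\begin{theorem}\label{koch}
Assume the Riemann Hypothesis for $\zeta(s)$, and let $d\geq9$. For every
sufficiently large $q$ there is an $L\in\cL(d,q)$ with
$$\limsup_{v\to\infty}\frac{|\psi_L(v)|}{\sqrt v\,\log^2v}>0.$$
\end{theorem}

\begin{proof}
Let $V_1$ be large and $V_{j+1}=V_j^{10}$. Put
$$A(z)=1+\sum_{j\geq1}g_j(z)V_j^{-z},\qquad
g_j(z)=\frac1{4\sqrt\pi}\int_{V_j^{0.225}}^{V_j^{0.235}}e^{(z-it)^2}\,dt.$$
The intervals of integration are disjoint, so $\sum_j|g_j|<\frac13$ on
$\cS$, and $|A-1|<\frac13$ on $\cS^+$. On the $j$-th interval
$t^{4.25}\leq V_j\leq t^{4.45}$. Hence $|A^*|\ll\yy^{4.45x}$ for
$0\leq x<\delta$, and on $\Sigma$
$$|A-1|\ll V_1^{-0.002}\yy^{-1.01},\qquad
|\chi A^*/A|\ll_dq^{-\delta_0}\yy^{-4.55x}\leq q^{-\delta_0}\yy^{-1.09}.$$
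For large $V_1$ and $q$, Theorem \ref{correction} applies with $H=0$ and
$r=A-1$. On the line $x=c=0.244$ the resulting $L$ satisfies
\begin{equation}\label{three}
\log L(\tfrac12+z)=\varphi+\log(1+\Delta)+\log A,\qquad
|\Delta|\ll\yy^{-1.1}.
\end{equation}

Let $V=V_j$, $T_1=V^{0.225}$, $T_2=V^{0.235}$ and
$W(z)=e^{z^2/T_2^2}-e^{z^2/T_1^2}$. We consider
$$J=\frac1{2\pi i}\int_{(c)}\log L(\tfrac12+z)\,V^z\,
\frac{W(z)}{\frac12+z}\,dz.$$
Let $\Pi(v)=\sum_{2\leq n\leq v}\Lambda_L(n)/\log n$. Moving the line to
$x=1$ we find
$$J=\int_1^\infty\frac{\Pi(v)}{\sqrt v}\,w\Big(\log\frac Vv\Big)\frac{dv}v,$$
where $w$ is the difference of two centred Gaussian probability densities,
of variances $2/T_2^2$ and $2/T_1^2$. If $\psi_L(v)=o(\sqrt v\log^2v)$,
then $\Pi(v)=o(\sqrt v\log v)$, and so $J=o(\log V)$.

We now evaluate $J$ from \eqref{three}. On $\cS$,
$$\Big|\frac{W(z)}{\frac12+z}\Big|\ll
\min\Big(\frac\yy{T_1^2},\ \frac{e^{-y^2/T_2^2}}\yy\Big).$$
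In the term with $\varphi$ we move the line to $x=-c$, and get
$O(V^{-c}\log^2V)$. The term with $\Delta$ is $O(V^cT_1^{-1.1})=o(1)$. In
the last term we write
$$\log A=g_jV^{-z}+O\Big(V^{-2c}+\sum_{i<j}|g_i|+V_{j+1}^{-c}\Big).$$
The three errors contribute $O(V^{-c}\log V)$, $O(V^cT_1^{-2}V_{j-1})$ and
$O(V^{-9c}\log V)$, which all tend to zero. In the main term we move the
line to $x=0$, and obtain
$$J=\frac1{2\pi}\int_\RR g_j(iy)\,\frac{W(iy)}{\frac12+iy}\,dy+o(1)
=\frac1{8\pi i}\log\frac{T_2}{T_1}+O(1).$$
Since $\log(T_2/T_1)=0.01\log V$, this is not $o(\log V)$.
\end{proof}

\section{Remarks on the degree, automorphy, and the zeta function itself}

Our theorems do not say that $\zeta(s)$ has multiple zeros or values as
large as those of Theorem \ref{main}. They say which of its properties
cannot be enough to exclude this.

The functions we construct are not automorphic. By \eqref{small} and
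Proposition \ref{window}(a), their coefficients satisfy
$\sum_p|b_p|^2/p<\infty$, whereas the Rankin--Selberg square of an
automorphic $L$-function has a pole at $s=1$ \cite{JS}. Asking only that
this sum have its usual size does not rescue the situation. If $L$ is the
function of Theorem \ref{main}, then $\zeta(s)L(s)$ has degree $d+1$, has
its zeros on the line, satisfies $\sum_{p\leq v}|1+b_p|^2/p\sim\log\log v$,
and still has zeros of multiplicity $(\frac d2-o(1))K(t)$.

The restriction $d\geq9$ comes from the two conditions $\delta<\frac14$ and
$d\delta/2>1$. We do not know the least degree for which the theorems hold.
In degree one the Selberg class contains only $\zeta(s)$ and shifted
Dirichlet $L$-functions \cite{KP}, so no such construction exists there.

We end with a guess. An improvement of Littlewood's bounds for $\zeta(s)$
must use something our examples lack, and the natural candidate is the
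additive structure of the integers, in a stronger form than the one
functional equation it implies. In the terms of \cite{Bu}, this would mean
the full Poisson formula on the adeles, in degree one.

\end{document}
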